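\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4,enumitem}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\bA}{\mathbf A}\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Quat}{Quat}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\BL}{BL}
\DeclareMathOperator{\Flag}{Flag}\DeclareMathOperator{\Fl}{Fl}
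\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Skew}{Skew}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Nondegenerate polygons, real Bruhat cells\\ and theta characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spaces of locally convex curves have finite dimensional counterparts: varieties of closed chains of real flags in prescribed relative positions. The intersection of two opposite open Bruhat cells is one example. The space of nondegenerate polygons in $\RR\PP^n$ is another. We determine the homotopy type of both, for every $n$. More generally, every plane curve singularity defines such a real variety, and we prove that it is homotopy equivalent to a disjoint union of copies of a complex projective variety: the variety of theta characteristics of the singularity. For $N$-gons with $N$ prime to $n+1$, the integral homology is free and we compute all Betti numbers.

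The proof passes through a space of symmetric matrices with prescribed characteristic polynomial, which is compared with chains of flags by means of harmonic maps from a disk. This comparison also holds for complex flags and arbitrary matrices.
\end{abstract}

\section{Introduction}

Fix $n\ge1$ and write $r=n+1$. Set $\mathfrak a_j=e_{j+1}e_j^\top-e_je_{j+1}^\top$ and $\alpha_j(\theta)=\exp(\theta\mathfrak a_j)\in\Spin_{n+1}$. Let $\Quat_{n+1}\subset\Spin_{n+1}$ be the preimage of the diagonal matrices. A curve in $\Spin_{n+1}$ is \emph{locally convex} if its logarithmic derivative is a combination of $\mathfrak a_1,\dots,\mathfrak a_n$ with positive coefficients. Goulart and Saldanha \cite{GS} stratify the space $\cL_n$ of such curves from $1$ to $\Quat_{n+1}$ by the Bruhat cells which they cross, with the aim of finding its homotopy type.

If the $\mathfrak a_j$ act one at a time, in a prescribed order, we obtain instead the finite dimensional space
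\begin{equation}\label{eq:word}
\{(\theta_1,\dots,\theta_k)\in(0,\pi)^k \mid \alpha_{i_1}(\theta_1)\cdots\alpha_{i_k}(\theta_k)\in\Quat_{n+1}\}.
\end{equation}
Its points are closed chains of complete flags in $\RR^r$, starting at the standard flag, whose $j$-th step changes the subspace of dimension $i_j$ and no other. We find the homotopy type of this space whenever the word $(i_1,\dots,i_k)$ comes from a plane curve singularity.

Let $P\in\CC\{z\}[x]$ be monic of degree $r$, with convergent coefficients and nonzero discriminant. Its roots $x_1(z),\dots,x_r(z)$ are Puiseux series. Consider the multivalued harmonic functions
\[ \ell_j(z)=2\operatorname{Re}\int_0^z x_j\,dz. \]
In a small punctured disk, the points where two of them agree form disjoint arcs $W_1,\dots,W_L$ issuing from $0$, the \emph{walls}. Let $S_a$ be the open \emph{sector} between $W_a$ and $W_{a+1}$, with $a$ taken modulo $L$.

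Let $\FF$ be $\RR$ or $\CC$. A basis of $\FF^r$ indexed by the roots defines a flag over a sector: its $k$-dimensional subspace is spanned by the $k$ vectors with smallest $\ell_j$. Let $Y_\FF(P)$ be the set of tuples $(F_1,\dots,F_L)$ of complete flags in $\FF^r$ such that, at each wall $W_a$, a single basis defines both $F_{a-1}$ over $S_{a-1}$ and $F_a$ over $S_a$. These are the Stokes filtrations of the theory of linear differential equations. Let $Y^\circ(P)\subset Y_\RR(P)$ be the subset where $F_1$ is the standard flag. If we choose a reduced word for the permutation at each wall, $Y^\circ(P)$ takes the form \eqref{eq:word}, by Corollary 1.2 of \cite{GS0}.

We now define a complex variety. If the curve $P=0$ has $b$ branches over $z=0$, then
\[ \cE=\CC((z))[x]/(P)=\CC((t_1))\times\dots\times\CC((t_b)),\qquad z=t_i^{r_i}. \]
For $\kappa\in\{0,1\}^b$, set $t^\kappa=(t_1^{\kappa_1},\dots,t_b^{\kappa_b})$ and $Q_\kappa(u,v)=\operatorname{Tr}_{\cE/\CC((z))}(t^\kappa uv)$. A \emph{lattice} is the $\CC[[z]]$-span of a $\CC((z))$-basis of $\cE$. It is \emph{self-dual} if the Gram matrix of this basis belongs to $\GL_r(\CC[[z]])$. Set
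\[ \Theta(P)=\bigsqcup_{\kappa}\{\Lambda\subset\cE\mid \Lambda\text{ is a lattice, self-dual for }Q_\kappa,\ x\Lambda\subseteq\Lambda\}. \]
This is a projective variety (Lemma \ref{lem:projective}). It is the local version of the set of theta characteristics of a curve \cite{Harris,Piontkowski}.

\begin{theo}\label{thm:theta}
For every $P$, the real variety $Y^\circ(P)$ is homotopy equivalent to the disjoint union of $2^{n+1-b}$ copies of $\Theta(P)$.
\end{theo}

In our two applications $P$ is quasi-homogeneous, for weights $\deg z=\mu>0$ and $\deg x=\nu>0$. Then $\cE$ is graded. We shift the grading of its $i$-th factor by $\frac12\deg t_i^{\kappa_i}$, so that $Q_\kappa$ has degree zero. A graded self-dual lattice has a homogeneous basis, and the multiset $\lambda=\{\lambda_1,\dots,\lambda_r\}$ of its degrees satisfies $\lambda=-\lambda$. Define
\begin{equation}\label{eq:d}
\begin{split}
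d_{\mu,\nu}(\lambda)={}&\sum_{i<j}\#\{m\in\ZZ_{>0}\mid\lambda_i+\lambda_j>m\mu\}\\
&-\sum_{i\le j}\#\{m\in\ZZ_{>0}\mid\lambda_i+\lambda_j>m\mu+\nu\}.
\end{split}
\end{equation}

Let $\BL_n$ be the set of real lower triangular $(n+1)\times(n+1)$ matrices with unit diagonal and nonzero southwest minors. It is the intersection of two opposite open Bruhat cells. In the triangular coordinates of \cite{GS}, it is the complement of the singular set.

\begin{theo}\label{thm:bruhat}
Let $P_n=\prod_{j=0}^n\bigl(x-(2j-n)z^{1/2}\bigr)\in\CC[x,z]$. For every $n$, the space $\BL_n$ is homotopy equivalent to the disjoint union of $2^{\lfloor(n+1)/2\rfloor}$ copies of $\Theta(P_n)$. The connected components $C$ of the set of graded lattices in $\Theta(P_n)$ are smooth projective varieties, and
\[ H_k(\Theta(P_n);\QQ)\cong\bigoplus_C H_{k-2d_{2,1}(\lambda(C))}(C;\QQ). \]
\end{theo}

For instance, $\BL_5$ has the homotopy type of $88$ points and $8$ disjoint spheres $\mathbb S^2$, and an elliptic curve gives $H_3(\BL_7;\QQ)\ne0$ (Example \ref{ex:bruhat}).

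A cyclic sequence of $N\ge n+2$ points in $\RR\PP^n$ is a \emph{nondegenerate polygon} if any $n+1$ consecutive points are independent. Let $\cP_n(N)$ be the space of such polygons whose first $n+1$ vertices are the coordinate points.

\begin{theo}\label{thm:polygons}
Let $r=n+1$ and $s=N-r$. The space $\cP_n(N)$ is homotopy equivalent to the disjoint union of $2^{r-\gcd(r,s)}$ copies of $\Theta(x^r-z^s)$.

If $\gcd(r,s)=1$, its integral homology is free, with Poincar\'e polynomial
\[ 2^n\sum_\lambda t^{2d_{r,s}(\lambda)}. \]
The sum runs over the systems $\lambda=-\lambda$ of representatives of $\ZZ+\frac n2$ modulo $r$ for which $\lambda+r\ZZ_{\ge0}$ is stable under adding $s$. There are $\binom{\lfloor r/2\rfloor+\lfloor s/2\rfloor}{\lfloor r/2\rfloor}$ such systems.
\end{theo}

All three results rest on a comparison which holds over both fields. Let $\mathfrak s_\RR$ be the space of complex symmetric $r\times r$ matrices, and $\mathfrak s_\CC$ the space of all complex $r\times r$ matrices. Write $\chi(\phi)=\det(x-\phi)$. Let $e$ be the order of the discriminant of $P$ at $0$, fix $M>2re$, and consider the affine variety
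\[ J_\FF(P)=\{\phi\in\mathfrak s_\FF[z]/(z^M)\mid\chi(\phi)\equiv P \bmod z^M\}. \]

\begin{theo}\label{thm:jets}
For $\FF=\RR$ or $\CC$ and every $P$, the spaces $Y_\FF(P)$ and $J_\FF(P)$ are homotopy equivalent.
\end{theo}

The study of $\BL_n$ goes back to a question of V.~Arnold. B.~Shapiro, M.~Shapiro and Vainshtein \cite{SSV} counted its connected components: there are $2,6,20,52$ for $n\le4$, and $3\cdot2^n$ afterwards. Alves and Saldanha \cite{AS} built a CW model by the method of itineraries. They showed that all components are contractible for $n\le4$, and that this fails for $n\ge5$. For smooth curves in $\mathbb S^2$ and $\mathbb S^3$, see \cite{Saldanha,AGS}. Spaces of polygons are torus quotients of open positroid varieties (see \cite{STWZ} for their description by Stokes filtrations). The cohomology of their \emph{complex} points was computed by Galashin and Lam \cite{GL}.

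Over $\CC$, comparisons between varieties of chains of flags and affine Springer fibers were proposed by Shende, Treumann and Zaslow \cite{STZ} and by Trinh \cite{Trinh}. The quasi-homogeneous case is studied in \cite{BBMY}. These works are guided by wild nonabelian Hodge theory \cite{BiquardBoalch}. The case $\FF=\CC$ of Theorem \ref{thm:jets} proves such a comparison of homotopy types for all plane curve singularities.

Several ideas in the proof have other sources. The relation between split real groups and square roots of line bundles on spectral curves is due to Hitchin \cite{Hitchin}; see also \cite{Schaposnik}. Dumas and Wolf \cite{DW} related convex polygons to polynomial cubic differentials. The description of harmonic maps of large energy by flats comes from \cite{KNPS,Mochizuki}. We use these ideas on a fixed small disk, where only Dirichlet problems need to be solved. For this reason no stability condition appears and $P$ is arbitrary.

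Section \ref{sec:facts} collects notation and the results which we quote. Section \ref{sec:matrices} compares matrices with harmonic maps, and Section \ref{sec:flags} compares harmonic maps with flags. We prove Theorem \ref{thm:jets} in Section \ref{sec:jets}, Theorem \ref{thm:theta} in Section \ref{sec:theta}, and Theorems \ref{thm:bruhat} and \ref{thm:polygons} in Section \ref{sec:applications}. Section \ref{sec:final} returns to smooth curves.

\section{Notations and facts}\label{sec:facts}

We fix $\FF$ and $P$, and write $Y$, $J$ and $\mathfrak s$. Let $K=\mathrm O_r$ if $\FF=\RR$, and $K=\mathrm U_r$ if $\FF=\CC$. This group acts on flags and, by conjugation, on matrices. Let $D_\rho=\{|z|<\rho\}$ and $C_\rho=\partial D_\rho$. All radii are bounded by a small constant which depends on $P$ only.

\subsection{Walls and flags}

In polar coordinates, for $i\neq j$, we have $\ell_i-\ell_j=\rho^\beta f(\rho^{1/m},\theta)$. Here $\beta\ge1$, $f$ is real analytic, and $f(0,\theta)=c\cos(\beta\theta+\theta_0)$ with $c\ne0$. Thus the walls are graphs $\theta=\theta_a(\rho)$ of convergent Puiseux series, which are disjoint for small $\rho$. We call the curves
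\[ \theta=(1-s)\theta_a(\rho)+s\,\theta_{a+1}(\rho),\qquad s\in[0,1]\text{ fixed}, \]
\emph{rays}. They foliate the punctured disk.

\begin{lemma}\label{lem:rays}
Along a ray, each $|\ell_i-\ell_j|$ is either identically zero or a strictly increasing function of $\rho$.
\end{lemma}

\begin{proof}
For $\theta$ in a compact interval, write $\ell_i-\ell_j=\rho^\beta v\prod(\theta-\theta_{a'}(\rho))$, with $v$ analytic in $(\rho^{1/m},\theta)$ and nowhere zero. Along a ray, each factor of the product is, up to sign, a convex combination of two nonnegative Puiseux series $f$ from a finite list. Given $\epsilon>0$, these satisfy $\rho f'\ge-\epsilon f$ for small $\rho$. Also $\rho\frac d{d\rho}\log|v|\to0$, uniformly in $s$. Hence, unless a factor vanishes identically, $\rho\frac d{d\rho}\log|\ell_i-\ell_j|>\beta/2$ for small $\rho$.
\end{proof}

We label the roots locally and set $\ell=\diag(\ell_1,\dots,\ell_r)$. For $g\in\GL_r(\FF)$, let $\Fl_a(g)$ be the flag defined over $S_a$ by the columns of $g^{-1}$. Thus $\Fl_a(g)=\Fl_a(g')$ if and only if
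\begin{equation}\label{eq:same}
(g'g^{-1})_{ij}=0\quad\text{whenever }\ell_i>\ell_j\text{ on }S_a.
\end{equation}
We say that $g$ is \emph{adapted} to $y=(F_a)\in Y$ at $W_a$ if $\Fl_{a-1}(g)=F_{a-1}$ and $\Fl_a(g)=F_a$.

\begin{lemma}\label{lem:smooth}
The set $Y$ is a smooth semialgebraic submanifold of $\Flag^L$.
\end{lemma}

\begin{proof}
The pairs $(F,F')$ allowed at a wall form one $\GL_r(\FF)$-orbit. Identify $T_F^*\Flag$ with the space $\mathfrak n(F)$ of nilpotent endomorphisms preserving $F$. The conormal space of the orbit consists of the pairs $(\xi,-\xi)$ with $\xi\in\mathfrak n(F)\cap\mathfrak n(F')$. So the $L$ conditions are transversal unless some $\xi\neq0$ belongs to every $\mathfrak n(F_a)$.

Given such $\xi$, set $u=\max\{\ell_i-\ell_j\mid(g\xi g^{-1})_{ij}\ne0\}$ on $S_{a-1}\cup W_a\cup S_a$, with $g$ adapted at $W_a$. By \eqref{eq:same} these definitions agree. The function $u$ is subharmonic in the punctured disk, negative on the sectors, and tends to $0$ at the origin. This contradicts the maximum principle.
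\end{proof}

Embed $\Flag^L$ in a Euclidean space by representing subspaces by orthogonal projections. Let $\cN\subseteq\Flag^L$ be the interior of the set of points whose nearest point in $\overline Y$ is unique and belongs to $Y$. By Lemma \ref{lem:smooth}, $\cN$ is a semialgebraic neighborhood of $Y$. The nearest point map $\pr:\cN\to Y$ is continuous and $K$-equivariant.

\subsection{Harmonic maps}

Let $X$ be the space of positive definite Hermitian matrices over $\FF$, with metric $\tr(h^{-1}dh)^2$ and distance $d$. It is complete, simply connected and nonpositively curved. For a map $h:D_\rho\to X$, set
\[ \Phi=\tfrac12h^{-1}dh=\phi_h\,dz+\phi_h^\dagger\,d\bar z,\qquad\nabla=d+\Phi. \]
Here $\dagger$ is the adjoint for the metric, while $*$ will denote conjugate transposition. The connection $\nabla$ preserves $h$. The map $h$ is harmonic if and only if $\phi_h$ is holomorphic for $\nabla^{0,1}$. In that case $\chi(\phi_h)$ has holomorphic coefficients.

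Conversely, let $\phi$ be an endomorphism of a holomorphic bundle on the disk. A Hermitian metric $k$, with Chern connection $\nabla_k$, is \emph{harmonic} if $\nabla_k-\phi\,dz-\phi^\dagger d\bar z$ is flat. The Gram matrix of $k$ in a flat frame is then a harmonic map.

\begin{fact}[\cite{Hamilton,Cheng}]\label{fact:maps}
Every continuous map $C_\rho\to X$ has a unique harmonic extension. The distance between two harmonic maps is subharmonic. On a compact subset of $D_\rho$, a harmonic map satisfies $|dh|\le C\operatorname{diam}h(D_\rho)$, with $C$ independent of $h$. Locally bounded families of harmonic maps are precompact in $C^\infty_{\rm loc}$.
\end{fact}

In particular, the harmonic extension depends continuously on the boundary values.

\begin{fact}[\cite{Donaldson}, Theorem 2; see also \cite{LM}, Section 2]\label{fact:donaldson}
For a holomorphic bundle with an endomorphism over a closed disk, every smooth metric on the boundary extends uniquely to a harmonic metric.
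\end{fact}

The linearized equation is a Dirichlet Laplacian plus a nonnegative operator. By the implicit function theorem, this extension depends continuously on all the data, in the $C^\infty$ topology.

\begin{fact}[Simpson's estimate \cite{Simpson}, in the form of \cite{Mochizuki}, Section 2]\label{fact:simpson}
Let $h$ be harmonic on a disk and let $T\ge1$. Suppose that the eigenvalues of $\phi_h/T$ are bounded by $C_0$. On a smaller concentric disk:
\begin{enumerate}[label=(\roman*)]
\item $|\phi_h|_h\le CT$.
\item Suppose also that these eigenvalues stay within $\frac1{100}\min_{i\ne j}|c_i-c_j|$ of distinct numbers $c_1,\dots,c_r$, one near each, and that $T$ is large. Then the eigenprojections $\pi_j$ of $\phi_h$ satisfy
$|\pi_j-\pi_j^\dagger|_h+|\nabla\pi_j|_h\le Ce^{-cT}$.
\end{enumerate}
The positive constants $C,c$ do not depend on $h$ or $T$.
\end{fact}

\subsection{Moderate sequences}

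We shall consider sequences of objects together with numbers $T\to\infty$, and we omit the index. Write $h\approx h'$ on a set if $d(h,h')=o(T)$ uniformly on it. A quantity is \emph{exponentially small} if it is $O(e^{-cT})$ for some $c>0$. A sequence $g\in\GL_r(\FF)$ is \emph{moderate} if $\|g^{\pm1}\|\le e^{o(T)}$.

Consider the locally defined harmonic maps
\[ m_g(z)=g^*e^{2T\ell(z)}g. \]
For $G=g'g^{-1}$, we have $m_g(z)\approx m_{g'}(z)$ if and only if
\begin{equation}\label{eq:entries}
|(G^{\pm1})_{ij}|\le e^{T(\ell_j(z)-\ell_i(z))+o(T)}\quad\text{for all }i,j.
\end{equation}
If $g$ and $g'$ are moderate, only the pairs with $\ell_i(z)>\ell_j(z)$ need to be checked.

For $y=(F_a)\in Y$, define $m_y=m_{y,T}$ on $\overline{S_a}$ to be $m_k$, for any $k\in K$ with $\Fl_a(k)=F_a$. On a wall this depends only on the subspaces shared by the two adjacent flags. So $m_y(z)$ is well defined and continuous in $(y,T,z)$. If $g$ is moderate and $\Fl_a(g)=F_a$, then $m_g\approx m_y$ on $\overline{S_a}$, by \eqref{eq:same} and \eqref{eq:entries}.

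\begin{fact}[{\L}ojasiewicz; \cite{BCR}, Section 2.6]\label{fact:loj}
Let $f_1,f_2$ be continuous semialgebraic functions on a closed semialgebraic subset of a Euclidean space. Then $|f_1(v)|\le C(1+|v|)^k$ for some $C,k$. If $f_2$ vanishes wherever $f_1$ does, then $|f_2(v)|^{k'}\le C(1+|v|)^k|f_1(v)|$ for some $C,k,k'>0$.
\end{fact}

For $y\in Y$, let $\delta(y)>0$ be its distance to the complement of $\cN$. A sequence $y\in Y$ is \emph{moderate} if $\delta(y)\ge e^{-o(T)}$. The map $y\mapsto(y,1/\delta(y))$ is a closed embedding. By Fact \ref{fact:loj}, $y$ is therefore moderate if and only if it has moderate adapted matrices at all walls.

\section{Matrices and harmonic maps}\label{sec:matrices}

Let $\cA_\rho$ be the space of holomorphic maps $D_\rho\to\mathfrak s$, and $\cH_\rho$ the space of harmonic maps $D_\rho\to X$. Both carry the compact-open topology. Let $\|\cdot\|_\rho$ be the supremum over $D_\rho$ of the coefficients of a polynomial in $x$. Set
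\begin{align*}
\cA_\rho(\epsilon)&=\{\phi\in\cA_\rho\mid\|\chi(\phi)-P\|_\rho\le\epsilon\},\\
\cH_\rho(\epsilon)&=\{(T,h)\mid T\ge1/\epsilon,\ \|\chi(\phi_h/T)-P\|_\rho\le\epsilon,\ d(h(0),I)\le\epsilon T\}.
\end{align*}

\begin{lemma}\label{lem:correspondence}
There are continuous $K$-equivariant maps $\bH:\cA_\rho\to\cH_{\rho/2}$ and $\bA:\cH_\rho\to\cA_{\rho/2}$ which preserve characteristic polynomials, with $\bH(\phi)(0)=I$. The compositions $\bA\bH$ and $\bH\bA$ are homotopic to restriction maps, and $\bH$ and $\bA$ commute with restriction up to homotopy. These homotopies are equivariant, preserve characteristic polynomials, and preserve any upper bound on $d(h(0),I)$.
\end{lemma}

\begin{proof}
Given $\phi$, let $k$ be its harmonic metric with $k=I$ on $C_{\rho/2}$. Let $u$ be the flat frame with $u(0)=k(0)^{-1/2}$, and set $\bH(\phi)=u^*ku$. If $\phi$ is symmetric, the dual metric $\bar k^{-1}$ solves the same problem, so $\bar kk=I$. The antilinear involution $v\mapsto\overline{kv}$ is then parallel for $\nabla_k$, exchanges $\phi$ and $\phi^\dagger$, and fixes $u(0)$. Hence it fixes $u$. The Hermitian matrix $\bH(\phi)=u^\top u$ is thus real.

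Given $h$, apply Fact \ref{fact:donaldson} to $(\CC^r,\nabla^{0,1})$ with the zero endomorphism. We obtain a metric $h_0$ with flat Chern connection, equal to $h$ on $C_{\rho/2}$. Let $v$ be its parallel frame with $v(0)=h(0)^{-1/2}$. This frame is holomorphic, and we set $\bA(h)=v^{-1}\phi_hv$. If $h$ is real, it also defines a holomorphic bilinear form, for which $\phi_h$ is symmetric. This form identifies the bundle with its dual isometrically for $h$, and hence, by uniqueness, for $h_0$. It is therefore parallel for $h_0$. So $v^\top hv=I$ and $\bA(h)$ is symmetric.

We have $\bA\bH(\phi)=g^{-1}\phi g$, with $g$ holomorphic and $g(0)$ positive definite. If $\FF=\RR$, then $g$ is complex orthogonal. Deform $g$ to $I$ through $g(tz)$ and then $g(0)^t$.

For $\bH\bA$, note that $k_0=v^*hv$ is a harmonic metric for $\bA(h)$. Repeat the construction of $\bH$ with boundary values $k_0^t$, $t\in[0,1]$; if $\FF=\RR$, these satisfy $\bar kk=I$. This joins $\bH\bA(h)$ to $h(0)^{-1/2}h\,h(0)^{-1/2}$. We continue to $h$ through $h(0)^{-t/2}h\,h(0)^{-t/2}$.

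Finally, moving the circle $C_{\rho/2}$ gives the homotopies for restriction.
\end{proof}

\begin{lemma}\label{lem:hensel}
There is $\delta_0>0$ with the following property. Let $\phi\in\cA_\rho$ satisfy $|\chi(\phi)-P|\le\delta_0|z|^{M-1}$. Then there is a polynomial $u$ in $x$, with holomorphic coefficients, such that $\phi+u(\phi)\in\cA_\rho(0)$. It depends continuously on $\chi(\phi)$, and its coefficients are bounded by $C|\chi(\phi)-P|\,|z|^{-2(r-1)e}$. If $\chi(\phi)\equiv P\bmod z^M$, the same congruence holds for $\phi+t\,u(\phi)$, $t\in[0,1]$.
\end{lemma}

\begin{proof}
We have $|x_i-x_j|\ge c|z|^e$. By Rouch\'e's theorem, for $z\ne0$ the polynomial $\chi=\chi(\phi)$ has roots $x_j'$ with
\[ |x_j'-x_j|\le C|\chi-P|\,|z|^{-(r-1)e}\le\tfrac c4|z|^e. \]
Let $u$ be the polynomial of degree less than $r$ with $u(x_j')=x_j-x_j'$. Its coefficients are single valued and satisfy the stated bound, so they extend over $0$. A polynomial in a symmetric matrix is symmetric, so $\phi+u(\phi)\in\cA_\rho(0)$. The last claim follows from
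\[ \chi(\phi+t\,u(\phi))=(1-t)\chi+tP+O(\max_j|x_j'-x_j|^2).\qedhere \]
\end{proof}

Let $\cA$ be the mapping telescope of the restriction maps $\cA_\rho(0)\to\cA_{\rho/2}(0)\to\cdots$.

We shall twice use the following criterion. Suppose that the target of a map has the homotopy type of a finite complex, as semialgebraic sets do. Suppose that the map induces bijections on free homotopy classes of maps from finite complexes. Then it is a weak equivalence. Indeed, it has a right homotopy inverse, it is bijective on $\pi_0$, and it has trivial kernel on every homotopy group.

\begin{lemma}\label{lem:truncation}
Truncation $\cA\to J$ is a weak equivalence.
\end{lemma}

\begin{proof}
A compact family with $\chi\equiv P\bmod z^M$ satisfies the hypothesis of Lemma \ref{lem:hensel} on a small disk. Regard a compact family in $J$ as a family of polynomials. That lemma deforms it into $\cA_\rho(0)$, while its truncation stays in $J$. This proves surjectivity on homotopy classes.

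Suppose that two families in $\cA_\rho(0)$ have homotopic truncations. Join each family to its truncation by line segments, and concatenate with the given homotopy. Lemma \ref{lem:hensel} corrects the result on a smaller disk without changing its ends.
\end{proof}

\begin{lemma}\label{lem:retraction}
Given $\rho$ and $\epsilon'>0$, there are $\epsilon>0$ and a homotopy of maps $\cA_\rho(\epsilon)\to\cA_{\rho/8}(\epsilon')$ from the restriction to a map into $\cA_{\rho/8}(0)$. At all times it takes $\cA_\rho(0)$ into $\cA_{\rho/8}(0)$.
\end{lemma}

\begin{proof}
By Facts \ref{fact:simpson}(i) and \ref{fact:maps}, the set $\bH(\cA_\rho(1))$ is precompact. Hence so is $\bA\bH(\cA_\rho(1))$. By Lemma \ref{lem:correspondence}, we may therefore assume that $\phi$ lies in a fixed compact subset of $\cA_{\rho/4}$.

As $\epsilon\to0$, the truncation $j\phi$ then approaches $J$ uniformly. Let $R$ be a retraction onto $J$ of a neighborhood of this algebraic set, and put $\phi_1=\phi+R(j\phi)-j\phi$. The polynomial $\chi(\phi_1)-P$ is divisible by $z^M$ and is uniformly small on $D_{\rho/8}$. By the Schwarz lemma, Lemma \ref{lem:hensel} applies. It gives $\phi_2\in\cA_{\rho/8}(0)$ with $\phi_2-\phi\to0$ uniformly as $\epsilon\to0$. If $\chi(\phi)=P$, then $\phi_2=\phi$. Use the segment from $\phi$ to $\phi_2$.
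\end{proof}

\section{Harmonic maps and flags}\label{sec:flags}

A sequence $h\in\cH_\rho$ is \emph{admissible} if $d(h(0),I)=o(T)$ and $\chi(\phi_h/T)\to P$ locally uniformly. By Fact \ref{fact:simpson}(i), it then satisfies $|dh|=O(T)$ on compact sets.

\begin{lemma}\label{lem:flat}
Every $p\in D_\rho\smallsetminus\{0\}$ has a neighborhood $U_p$ with the following property. For every admissible sequence there is an $h(p)$-orthonormal basis $f_1,\dots,f_r$ of $\FF^r$ such that $|f_j-\pi_j(p)f_j|_{h(p)}$ is exponentially small and
\[ h\approx m_g\text{ on }U_p,\qquad g=e^{-T\ell(p)}(f_1\cdots f_r)^{-1}. \]
\end{lemma}

\begin{proof}
Fact \ref{fact:simpson}(ii) applies on a fixed disk around $p$. Thus
\[ \Phi=T\sum_j d\tilde\ell_j\,\pi_j+O(Te^{-cT}), \]
where the functions $\tilde\ell_j$, built from the eigenvalues of $\phi_h/T$, vanish at $p$ and tend to $\ell_j-\ell_j(p)$. Choose a vector $\xi$ at $p$ for which the $d\ell_j(\xi)$ are distinct. The operator $\Phi(\xi)$ is self-adjoint and defined over $\FF$. Let the $f_j$ be its unit eigenvectors. They have the first property.

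Transport the $f_j$ by $\nabla$ along segments from $p$. In the resulting orthonormal frame, $\pi_j$ is within $O(e^{-cT})$ of the $j$-th coordinate projection. A constant vector $v$ satisfies $\nabla v=\Phi v$. So its coordinates $\zeta$ satisfy $\zeta'=(T\tilde\ell'+O(Te^{-cT}))\zeta$ along each segment. Take $U_p$ so small that every $\ell_i-\ell_j$ oscillates by less than $c/2$ on it. Gronwall's inequality, applied to $e^{-T\tilde\ell}\zeta$, gives $\zeta(z)=e^{T\tilde\ell(z)}(I+o(1))\zeta(p)$. This is the second property.
\end{proof}

The matrix $g$ above may be exponentially large. We correct it by moving towards the origin.

\begin{lemma}\label{lem:moderate}
Every $p\in D_\rho\smallsetminus\{0\}$ has a neighborhood $V_p$ such that every admissible sequence satisfies $h\approx m_g$ on $V_p$ for some moderate $g$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the ray through $p$, and label the roots along it. Choose $q_1\in\gamma\cap U_p$ slightly closer to the origin than $p$. By Lemma \ref{lem:rays}, there is a neighborhood $V_p\subseteq U_p$ of $p$ on which
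\begin{equation}\label{eq:gap}
\ell_j-\ell_i\ge(\ell_j-\ell_i)(q_1)\quad\text{whenever }\ell_i(p)<\ell_j(p).
\end{equation}
Call a point $q\in\gamma$ with $|q|\le|q_1|$ \emph{good} if, for some $g$, we have $h\approx m_g$ both on $V_p$ and on a neighborhood of $q$. The point $q_1$ is good. Suppose that $q$ is good, that $|q'|<|q|$, and that the arc of $\gamma$ from $q$ to $q'$ lies in a single $U_{p'}$, where $h\approx m_{g'}$. We show that $q'$ is good.

Set $G=e^{T\ell(q)}g(g')^{-1}e^{-T\ell(q)}$. Apply \eqref{eq:entries} at the points near $q$. Since $d(\ell_i-\ell_j)\ne0$, the off-diagonal entries of $G^{\pm1}$ are exponentially small. The diagonal entries have modulus $e^{o(T)}$.

Order the indices by $\ell_j(q)$, grouping ties into blocks. Gaussian elimination gives $G=G_+G_-$, with $G_+$ block upper triangular with identity diagonal blocks, and $G_-$ block lower triangular. Both factors and their inverses again have exponentially small off-diagonal entries, and diagonal entries of modulus $e^{o(T)}$. Set
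\[ g''=e^{-T\ell(q)}G_+^{-1}e^{T\ell(q)}g=e^{-T\ell(q)}G_-e^{T\ell(q)}g'. \]
By \eqref{eq:entries}, \eqref{eq:gap} and Lemma \ref{lem:rays}, the first expression gives $m_{g''}\approx m_g$ on $V_p$. If $\ell_i(q)\ge\ell_j(q)$, then $(\ell_i-\ell_j)(q')\le(\ell_i-\ell_j)(q)$. So the second expression gives $m_{g''}\approx m_{g'}$ at $q'$, and also near $q'$, since the off-diagonal entries are exponentially small. Thus $q'$ is good.

By compactness of arcs, all $q$ are good. The matrix $g$ attached to $q$ satisfies
\[ d(g^*g,I)\le d(g^*g,m_g(q))+d(m_g(q),h(q))+d(h(q),I)\le C|q|T+o(T). \]
Let $q\to0$ and use a diagonal argument.
\end{proof}

If $h(z)$ has simple spectrum, let $F(h(z))$ be the flag of its eigenvectors, in increasing order of the eigenvalues. Suppose that $z\in S_a$ and $h(z)\approx m_g(z)$, with $g$ moderate. Then
\begin{equation}\label{eq:eigen}
\begin{gathered}
\text{the eigenvalues of }h(z)\text{ are }e^{2T\ell_j(z)+o(T)},\\
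F(h(z))\text{ is exponentially close to }\Fl_a(g).
\end{gathered}
\end{equation}
The first claim follows from the min-max principle. For the second, let $\ell_1<\dots<\ell_r$ on $S_a$. A unit vector $v$ in the $k$-th subspace of $F(h(z))$ satisfies $|(gv)_j|\le e^{T(\ell_k-\ell_j)(z)+o(T)}$, which is exponentially small for $j>k$.

Choose \emph{marked points} $p_a\in S_a\cap D_\rho$, and set
\[ \sigma(h)=\pr\bigl(F(h(p_1)),\dots,F(h(p_L))\bigr)\in Y \]
wherever this is defined. The map $\sigma$ is continuous and $K$-equivariant.

\begin{lemma}\label{lem:reading}
Fix $\rho$, and let the marked points range over compact subsets of the sectors. There is $\rho'<\rho$ such that, for every admissible sequence, $\sigma(h)$ is eventually defined, is moderate, and satisfies $h\approx m_{\sigma(h)}$ on $C_{\rho'}$.
\end{lemma}

\begin{proof}
In this proof all exponential rates are independent of the sequence. Divide $C_{\rho/2}$ into closed arcs $I_l$ with endpoints off the walls. Take each arc inside some $V_p$ and meeting at most one wall. Lemma \ref{lem:moderate} gives moderate $g_l$ with $h\approx m_{g_l}$ on $I_l$.

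Consider the equations \eqref{eq:same} which say that $g_l$ and $g_{l+1}$ define the same flag at the common endpoint of their arcs. They are polynomial in the $g_l^{\pm1}$. By \eqref{eq:entries}, our matrices satisfy them up to exponentially small errors. Apply Fact \ref{fact:loj} to the total error and to the distance from the set of solutions (truncated at $1$). It gives an exact solution exponentially close to $(g_l)$. This solution defines a moderate $y\in Y$.

By Lemma \ref{lem:moderate} and \eqref{eq:eigen}, the flag $F(h(z))$ varies by an exponentially small amount on each connected compact subset of a sector. Hence $(F(h(p_a)))_a$ is exponentially close to $y$. Since $\delta(y)\ge e^{-o(T)}$, this tuple lies in $\cN$. So $\sigma(h)$ is defined, is exponentially close to $y$, and is moderate.

We next claim that $h\approx m_{g_l}$ at every point $z$ of a ray through $I_l$ with $0<|z|\le\rho/2$. Cover the ray from $I_l$ to $z$ by a finite chain of sets $V_p$, with moderate matrices. Two consecutive matrices satisfy \eqref{eq:entries} at a point of the ray which is at least as far from $0$ as $z$. By Lemma \ref{lem:rays} and moderateness, they satisfy it at $z$. This proves the claim. It holds uniformly on compact sets, because both maps are $O(T)$-Lipschitz.

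If $I_l$ meets $S_a$, then $\Fl_a(g_l)$ is within $O(e^{-cT})$ of the $a$-th flag of $\sigma(h)$. Represent these flags by $k,k'\in K$ with $k-k'=O(e^{-cT})$. Choose $\rho'<\rho/2$ such that all $|\ell_i-\ell_j|<c$ on $C_{\rho'}$. By \eqref{eq:entries}, we have $m_{g_l}\approx m_k\approx m_{k'}=m_{\sigma(h)}$ on $C_{\rho'}\cap\overline{S_a}$. Together with the claim, this completes the proof.
\end{proof}

The next lemma goes in the opposite direction.

\begin{lemma}\label{lem:dirichlet}
Let $y\in Y$ be moderate. Let $h$ be harmonic on $D_\rho$ and continuous on its closure, with $h\approx m_y$ on $C_\rho$. Then $h$ is admissible and $\sigma(h)-y\to0$.
\end{lemma}

\begin{proof}
By Fact \ref{fact:maps}, we have $d(h,I)=O(T)$, and $|dh|=O(T)$ on compact subsets. Set $u=d(h,m_y)/T$, and let $g_a$ be moderate and adapted to $y$ at $W_a$. On $S_{a-1}\cup W_a\cup S_a$, the function $u$ differs by $o(1)$ from $d(h,m_{g_a})/T$. The latter functions are subharmonic, uniformly bounded, locally equi-Lipschitz, and $o(1)$ on $C_\rho$.

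Every subsequential limit of $u$ is therefore bounded and subharmonic on the punctured disk. It tends to zero at $C_\rho$, by comparison with harmonic measure in small half-disks. A single puncture does not affect the maximum principle for bounded functions, so the limit is zero. Thus $h\approx m_y$ on compact subsets of the punctured disk. By \eqref{eq:eigen}, $\sigma(h)-y\to0$. Also $d(h(0),I)\le C|z|T+o(T)$ for all small $z\ne0$, so $d(h(0),I)=o(T)$.

It remains to find the limit of $\chi(\phi_h/T)$. Work on a small disk in a sector. After a constant change of basis, $h\approx e^{2T\ell}$. Write $h=U^*e^{2\beta}U$, with $U$ upper unitriangular and $\beta$ real diagonal. Set $\omega=e^\beta\,dU\,U^{-1}e^{-\beta}$. Then $\Phi$ is conjugate to $d\beta+\frac12(\omega+\omega^*)$, and the energy density is proportional to
\[ \sum_j|d\beta_j|^2+\tfrac12\sum_{i<j}|\omega_{ij}|^2. \]
Let $B_k=\beta_1+\dots+\beta_k$. Varying $\beta_1,\dots,\beta_k$ by the same function gives
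\[ 2\Delta B_k=\sum_{i\le k<j}|\omega_{ij}|^2. \]
Now $e^{2B_k}$ is a principal minor of $h$, so the subharmonic function $B_k/T-(\ell_1+\dots+\ell_k)$ tends uniformly to zero. Integrating its Laplacian against a cutoff function shows that $\int|\omega|^2=o(T)$ locally. By Caccioppoli's inequality, its gradient tends to zero in $L^2_{\rm loc}$.

Hence a conjugate of $\phi_h/T$ tends to $\diag(x_j)$ in $L^2_{\rm loc}$, and $\chi(\phi_h/T)\to P$ in measure on the small disk. The coefficients are holomorphic and locally bounded on $D_\rho$, so they converge locally uniformly there.
\end{proof}

\section{Proof of Theorem \ref{thm:jets}}\label{sec:jets}

A sequence of points of $\cH_\rho(\epsilon)$ with $\epsilon\to0$ is admissible. By Lemma \ref{lem:reading}, $\sigma$ is therefore defined on all of $\cH_\rho(\epsilon)$ for small $\epsilon$. This remains true while the marked points move along compact paths in their sectors. For small $\epsilon$ and all large $T$ we obtain
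\[ \Psi_\rho:\cA_\rho(\epsilon)\to Y,\qquad\Psi_\rho(\phi)=\sigma(\bH(T\phi)). \]
Up to equivariant homotopy, this map is independent of $T$ and of the marked points. By Lemma \ref{lem:correspondence}, it commutes with restriction in the same sense. The maps $\Psi_\rho$ thus define a map $\Psi:\cA\to Y$.

\begin{prop}\label{prop:psi}
The map $\Psi$ is a weak equivalence.
\end{prop}

\begin{proof}
We use the criterion stated before Lemma \ref{lem:truncation}. Let $B$ be a finite complex.

\emph{Surjectivity.} Take $y:B\to Y$, and let $h$ be the harmonic extension of $m_{y,T}$ from $C_{2\rho}$. Sequences in a compact subset of $Y$ are moderate. By Lemma \ref{lem:dirichlet}, given $\epsilon$, for large $T$ the family $(T,h)$ lies in $\cH_\rho(\epsilon)$. Moreover $\sigma(h)$ is uniformly close to $y$, and hence homotopic to it.

The family $\phi=\bA(h)/T$ lies in $\cA_{\rho/2}(\epsilon)$, and
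\[ \Psi_{\rho/2}(\phi)=\sigma(\bH\bA(h))\simeq\sigma(h)\simeq y. \]
For small $\epsilon$, Lemma \ref{lem:retraction} deforms $\phi$ into $\cA_{\rho/16}(0)$ within the domain of $\Psi_{\rho/16}$.

\emph{Injectivity.} Take $\phi_0,\phi_1:B\to\cA_\rho(0)$ with homotopic images. Set $h_i=\bH(T\phi_i)$ and $y_i=\sigma(h_i)$. Let $\rho'$ be given by Lemma \ref{lem:reading} for the disk $D_{\rho/2}$. Write $\tau_{T'}(y)$ for the harmonic extension of $m_{y,T'}$ from $C_{\rho'}$. Join $h_i$ to $\tau_T(y_i)$ by interpolating their values on $C_{\rho'}$ along geodesics of $X$, and taking harmonic extensions $h_{i,t}$.

Fix $\epsilon>0$. We claim that, for large $T$, all the pairs
\[ (T,h_{i,t}),\quad t\in[0,1],\qquad\text{and}\qquad(T',\tau_{T'}(y_i)),\quad T'\ge T, \]
belong to $\cH_{\rho'/2}(\epsilon)$, at every point of $B$. Otherwise, take a sequence of counterexamples with $T\to\infty$. By Lemma \ref{lem:reading}, $y_i$ is moderate and $h_{i,t}\approx m_{y_i}$ on $C_{\rho'}$. Since $T'\ge T$, the sequence $y_i$ is also moderate with respect to $T'$. In both cases Lemma \ref{lem:dirichlet} gives a contradiction.

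Fix such a $T$, and a homotopy from $y_0$ to $y_1$. Its image is compact, so for large $T'$ the map $y\mapsto(T',\tau_{T'}(y))$ takes it into $\cH_{\rho'/2}(\epsilon)$. We have obtained homotopies in $\cH_{\rho'/2}(\epsilon)$:
\[ h_0\simeq\tau_T(y_0)\simeq\tau_{T'}(y_0)\simeq\tau_{T'}(y_1)\simeq\tau_T(y_1)\simeq h_1. \]
Apply $(T,h)\mapsto\bA(h)/T$ and Lemma \ref{lem:correspondence}. It follows that $\phi_0\simeq\phi_1$ in $\cA_{\rho'/4}(\epsilon)$. Since $\rho'$ does not depend on $\epsilon$, Lemma \ref{lem:retraction} gives $\phi_0\simeq\phi_1$ in $\cA_{\rho'/32}(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jets}]
By Lemma \ref{lem:truncation} and Proposition \ref{prop:psi}, the spaces $Y$ and $J$ are weakly equivalent. Both have the homotopy type of CW complexes.
\end{proof}

\section{Proof of Theorem \ref{thm:theta}}\label{sec:theta}

From now on $\FF=\RR$, and we write $\Theta=\Theta(P)$.

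\begin{lemma}\label{lem:projective}
The set $\Theta$ is a projective variety.
\end{lemma}

\begin{proof}
Let $\tilde R=\prod\CC[[t_i]]$, and choose $m$ with $z^m\tilde R\subseteq\CC[[z]][x]/(P)$. For $\Lambda\in\Theta$, write $\Lambda'=\tilde R\Lambda=\prod t_i^{a_i}\CC[[t_i]]$. Then $z^m\Lambda'\subseteq\Lambda\subseteq\Lambda'$. Taking dual lattices gives $(\Lambda')^\vee\subseteq\Lambda'\subseteq z^{-2m}(\Lambda')^\vee$. The exponents of $(\Lambda')^\vee$ are $-a_i$ plus constants, so the $a_i$ are bounded. All our lattices thus lie between two fixed ones. They form a closed subvariety of a finite union of Grassmannians.
\end{proof}

Let $\phi\in\cA_\rho(0)$. On the disk with coordinate $t_i$, the function $x$ is an eigenvalue of $\phi(t_i^{r_i})$, simple for $t_i\ne0$. Its eigenline has a holomorphic generator $v$ on the whole disk. Since $\phi$ is symmetric, $v^\top v$ can vanish only at $0$. Taking a square root, we write the eigenprojection as
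\[ t_i^{\kappa_i}w_iw_i^\top,\qquad\kappa_i\in\{0,1\}. \]
The vector $w_i$ is holomorphic off $0$, meromorphic at $0$, and unique up to sign. The number $\kappa_i$ records the monodromy of a unit eigenvector around a circle, so it is locally constant in $\phi$. Hence the pairs $(\phi,w)$, with $w=(w_1,\dots,w_b)$, form a principal $\{\pm1\}^b$-covering $\hat\cA_\rho\to\cA_\rho(0)$.

\begin{lemma}\label{lem:bundle}
There is a principal bundle $\hat\cA_\rho\to\Theta$ whose group $\mathcal G_\rho$ consists of the holomorphic maps $D_\rho\to\mathrm O_r(\CC)$.
\end{lemma}

\begin{proof}
Regard the $r$ coordinates of $w$ as elements $w^1,\dots,w^r$ of $\cE$. The eigenprojections add up to $I$, which says that $Q_\kappa(w^j,w^k)=\delta_{jk}$. Also $xw=\phi w$. So the $w^j$ span a lattice $\Lambda\in\Theta$, which depends continuously on $(\phi,w)$.

Conversely, given $\Lambda\in\Theta$, consider its elements which extend holomorphically to the punctured disks over $D_\rho$. They form a free module over the holomorphic functions on $D_\rho$. Any orthonormal basis $(w^j)$ of this module gives a point of $\hat\cA_\rho$, with $\phi_{jk}=Q_\kappa(xw^j,w^k)$. The group $\mathcal G_\rho$ acts simply transitively on such bases.

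It remains to find local sections. The standard charts of the space of lattices give bases whose entries are Laurent polynomials and vary continuously with $\Lambda$. Let $Q(z)$ be the Gram matrix, which is invertible on $D_\rho$. Solve $g'=-\frac12Q^{-1}Q'g$ with $g(0)^\top Q(0)g(0)=I$. Then $g^\top Qg=I$ on the whole disk.
\end{proof}

The inclusion $\mathrm O_r\subset\mathcal G_\rho$ is a homotopy equivalence. Hence $\hat\cA_\rho/\mathrm O_r\to\Theta$ is a weak equivalence, and so are the restriction maps between the spaces $\cA_\rho(0)$. By Proposition \ref{prop:psi}, each $\Psi_\rho:\cA_\rho(0)\to Y$ is a weak equivalence.

We compare two principal $\{\pm1\}^r$-coverings. Let $\tilde Y\to Y$ record orientations of the nonzero subspaces of $F_1$, including $\RR^r$. Let $\tilde\cA_\rho\to\cA_\rho(0)$ record eigenvectors $v_1,\dots,v_r$ of $\phi(p)$ with $v_j^\top v_j=1$, where $p=p_1$ is the first marked point.

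\begin{lemma}\label{lem:signs}
For large $T$, the map $\Psi_\rho$ lifts to a map $\tilde\cA_\rho\to\tilde Y$ which is equivariant for $\mathrm O_r\times\{\pm1\}^r$.
\end{lemma}

\begin{proof}
Let $h=\bH(T\phi)$, and label the roots so that $\ell_1<\dots<\ell_r$ on $S_1$. In the flat frame, $v_j$ is an eigenvector of $\phi_h(p)$ with $v_j^\top h(p)v_j=1$. So it is close, for $h(p)$, to exactly one of the two real vectors $\pm f_j$ of Lemma \ref{lem:flat}. This fixes the signs of the $f_j$.

We claim that the $k$-th subspace of $F(h(p))$ is transversal to the span of $f_{k+1},\dots,f_r$. It then receives an orientation from $f_1,\dots,f_k$. We transfer these orientations to the nearby first flag of $\sigma(h)$, and obtain the lift.

It suffices to prove the claim along any sequence with $T\to\infty$. Let $\omega=\sum_I\omega_If_I$ be a Euclidean unit $k$-vector spanning that subspace, where $f_I=\bigwedge_{j\in I}f_j$. Write $\ell_I=\sum_{j\in I}\ell_j$ and $I_0=\{1,\dots,k\}$. By \eqref{eq:eigen}, $|\omega_I|\le|\omega|_{h(p)}=e^{T\ell_{I_0}(p)+o(T)}$. Take $q\in U_p$ on the ray through $p$, with $|q|<|p|$. By Lemma \ref{lem:flat}, $|f_I|_{h(q)}=e^{T(\ell_I(q)-\ell_I(p))+o(T)}$. For $I\ne I_0$, Lemma \ref{lem:rays} gives $(\ell_I-\ell_{I_0})(q)<(\ell_I-\ell_{I_0})(p)$.

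If $\omega_{I_0}=0$, it follows that $|\omega|_{h(q)}\le e^{T(\ell_{I_0}(q)-c)}$ for some $c>0$. But by \eqref{eq:eigen}, every unit $k$-vector has $h(q)$-norm at least $e^{T\ell_{I_0}(q)-o(T)}$. So $\omega_{I_0}\ne0$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
The lift in Lemma \ref{lem:signs} is a weak equivalence, since $\Psi_\rho$ is one. The compact group $\mathrm O_r$ acts freely on both sides, so $\tilde\cA_\rho/\mathrm O_r\to\tilde Y/\mathrm O_r$ is a weak equivalence. As $\mathrm O_r$ acts simply transitively on oriented flags, $\tilde Y/\mathrm O_r=Y^\circ(P)$.

Now evaluate $t^{\kappa/2}w$ at the $r$ points over $p$, with fixed square roots. This identifies $\tilde\cA_\rho$ with $\hat\cA_\rho\times_{\{\pm1\}^b}\{\pm1\}^r$, where the sign of a branch acts on all its roots. Thus $\tilde\cA_\rho$ is the disjoint union of $2^{r-b}$ copies of $\hat\cA_\rho$. The theorem follows from $\hat\cA_\rho/\mathrm O_r\simeq\Theta$.
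\end{proof}

\section{Proofs of Theorems \ref{thm:bruhat} and \ref{thm:polygons}}\label{sec:applications}

Let $P$ be quasi-homogeneous, with weights $\mu,\nu$. After clearing denominators, the grading of $\cE$ gives an action of $\CC^*$ on $\Theta$. Its fixed points are the graded lattices. The following is an instance of the method of Goresky, Kottwitz and MacPherson \cite{GKM}.

\begin{prop}\label{prop:paving}
Each component $C$ of the fixed locus is smooth and projective. The set of points of $\Theta$ attracted to $C$ is a bundle of affine spaces over $C$, of rank $d(C)=d_{\mu,\nu}(\lambda(C))$. We have $H_k(\Theta;\QQ)\cong\bigoplus_CH_{k-2d(C)}(C;\QQ)$. If the fixed locus is finite, this holds over $\ZZ$.
\end{prop}

\begin{proof}
Let $\Skew$ and $\Sym$ be the graded spaces of skew-adjoint and self-adjoint $\CC((z))$-linear operators on $(\cE,Q_\kappa)$. A subscript $\Lambda$ indicates those which preserve $\Lambda$.

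In the space of all self-dual lattices, the attracting sets are the orbits $\mathcal O$ of the connected group of isometries which do not lower degrees. These are the usual Schubert strata, and they are smooth. The tangent space to $\mathcal O$ at a graded lattice $\Lambda$ is $(\Skew/\Skew_\Lambda)_{\ge0}$. The operator $x$ defines a section of the vector bundle on $\mathcal O$ with fibers $\Sym_{\ge\nu}/(\Sym_{\ge\nu}\cap\Sym_\Lambda)$. Its zero set is $\Theta\cap\mathcal O$.

At a graded zero $\Lambda$, the derivative of this section is $a\mapsto[x,a]$, up to sign. We claim that it maps degree $j\ge0$ onto degree $j+\nu$. A linear form on the target is $\Res\tr(\xi\,\cdot)\,dz$, for some $\xi\in\Sym_\Lambda$ of degree $-\mu-\nu-j$. If it annihilates the image, then $[\xi,x]=0$, so $\xi$ is multiplication by an element of $\cE$. An element of negative degree which preserves a lattice is zero. This proves the claim.

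So $\Theta\cap\mathcal O$ is smooth near the fixed points, and hence everywhere, by the action. Its fixed locus is smooth, and closed in $\Theta$. By Bia{\l}ynicki-Birula \cite{BB}, $\Theta\cap\mathcal O$ is a bundle of affine spaces over this locus, of rank
\[ \dim(\Skew/\Skew_\Lambda)_{>0}-\dim(\Sym/\Sym_\Lambda)_{>\nu}. \]
Let $(u_i)$ be a homogeneous basis of $\Lambda$. The two quotients have bases $z^{-m}u_i\wedge u_j$ for $i<j$, and $z^{-m}u_iu_j$ for $i\le j$, with $m\ge1$. These have degree $\lambda_i+\lambda_j-m\mu$, which gives \eqref{eq:d}.

Ordering the orbits by dimension filters $\Theta$ by closed subvarieties. The group $H^k_c(\,\cdot\,;\QQ)$ of each stratum is pure of weight $k$, so the connecting maps in the long exact sequences vanish. If all strata are affine spaces, they vanish over $\ZZ$ by parity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bruhat}]
For $P_n$, the functions $\ell_j$ are distinct real multiples of $\operatorname{Re}z^{3/2}$. There are three walls, and each one reverses the order. Thus $Y^\circ(P_n)$ consists of the triples of pairwise opposite flags with $F_1$ standard. The upper unitriangular group, which is contractible, acts simply transitively on the choices of $F_2$. When $F_2$ is the reversed coordinate flag, the choices of $F_3$ form $\BL_n$. So $Y^\circ(P_n)\simeq\BL_n$. Since $b=\lceil(n+1)/2\rceil$, the result follows from Theorem \ref{thm:theta} and Proposition \ref{prop:paving}.
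\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polygons}]
Take $P=x^r-z^s$, so that $b=\gcd(r,s)$. Put $\psi=N\theta/2\pi+r/2\in\RR/N\ZZ$. Up to a common positive factor, $\ell_j=-\cos(2\pi(\psi-j)/r)$, with $j\in\ZZ/r$. The $k$ smallest values correspond to the $k$ integers nearest to $\psi$.

A point of $Y$ therefore assigns a $k$-dimensional subspace $F_I$ to each interval $I$ of $k\le r$ integers, periodically modulo $N$. The conditions are that $F_I\subseteq F_{I'}$ for $I\subseteq I'$, and that $F_I\ne F_{I+1}$ for $k<r$. By induction on $k$, $F_I$ is the direct sum of the lines $F_{\{i\}}$, $i\in I$. So $Y$ is the space of all nondegenerate $N$-gons. The unitriangular group acts simply transitively on the splittings of the standard flag into lines. Hence $Y^\circ(P)\simeq\cP_n(N)$, and Theorem \ref{thm:theta} gives the first claim.

If $b=1$, then $\cE=\CC((t))$, with $z=t^r$ and $x=t^s$. Its graded pieces are lines, with degrees in $\ZZ+\kappa/2$. A graded lattice is thus determined by $\lambda$, which is a system of representatives modulo $r$. It is self-dual if and only if $\lambda=-\lambda$, and this forces $\kappa\equiv n\bmod2$. It is stable under $x$ if and only if $\lambda+r\ZZ_{\ge0}$ is stable under adding $s$. Proposition \ref{prop:paving} now gives the homology.

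The sets $\lambda+r\ZZ_{\ge0}$, translated by $r/2$, are the Maya diagrams of the self-conjugate partitions which are both $r$-cores and $s$-cores. Their number is the stated binomial coefficient, by a theorem of Ford, Mai and Sze \cite{FMS}.
\end{proof}

\begin{example}\label{ex:polygons}
Take $n=2$ and $s$ prime to $3$. Then $\lambda=\{-a,0,a\}$ with $a>0$. Either $a\equiv s\bmod3$ and $a\le s$, or $a\equiv-s\bmod3$ and $2a\le s$. For decagons, $s=7$, and $a=1,2,4,7$ give $d=0,0,1,0$. So $\cP_2(10)$ has Poincar\'e polynomial $4(3+t^2)$.

In general, $d=\lfloor a/3\rfloor$ if $2a\le s+3$, and $d=(s-a)/3$ otherwise. As $s\to\infty$, the Poincar\'e polynomial of $\Theta$ tends to $3/(1-t^2)$. This is the Poincar\'e series of the space of closed locally convex curves in $\mathbb S^2$ with prescribed initial frame \cite{Saldanha}.\hfill$\diamond$
\end{example}

\begin{example}\label{ex:bruhat}
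A lattice is self-dual if and only if it is its own orthogonal for $\sum_i\Res_{t_i=0}(uv\,t^\kappa dz)$. The forms $t^\kappa dz$ represent all differentials nonzero on each branch, modulo squares. Hence $\Theta$ depends only on the curve, and not on its projection to the $z$-axis.

For $n=2k-1$ we may thus exchange $x$ and $z$, and replace $P_n$ by $\prod_{i=1}^k(x-a_iz^2)$, with distinct $a_i$. Now $(\mu,\nu)=(1,2)$. Put $A=\diag(a_i)$. For $\kappa=0$, the graded lattices are $\bigoplus z^mV_m$, where
\[ V_m\subseteq V_{m+1}\subseteq\CC^k,\qquad V_m^\perp=V_{-1-m},\qquad AV_m\subseteq V_{m+2}. \]

Take $k=3$, so that $\lambda=\{-a,0,a\}$. For $a=0$ there is one point. For $a=1$ we get the conic of isotropic lines. For $a=2$ we get the four points $v^\top v=v^\top Av=0$. A larger $a$ would require an isotropic eigenvector of $A$, and there is none. The only other classes which contribute are the three $\kappa$ with two nonzero entries. Each gives two points, with $a=\frac12$. In all cases $d=0$. So $\Theta$ is the disjoint union of $\CC\PP^1$ and $11$ points, and
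\[ \BL_5\simeq8\,\mathbb S^2\sqcup88\text{ points}. \]
This agrees with the $96$ components of \cite{SSV}, and with the component of Euler characteristic $2$ found in \cite{AS}.

For $k=4$, $\kappa=0$ and $\lambda=\{-2,0,0,2\}$, the fixed locus is the elliptic curve $v^\top v=v^\top Av=0$ in $\CC\PP^3$, and $d=1$. Hence $H_3(\BL_7;\QQ)\ne0$.\hfill$\diamond$
\end{example}

\section{Final remarks}\label{sec:final}

Theorem \ref{thm:theta} does not cover the words in \eqref{eq:word} which do not come from a singularity. Theorem \ref{thm:bruhat} reduces the Betti numbers of $\BL_n$ to those of explicit smooth projective varieties, but we have not found a closed formula for them. Over $\CC$, we make no claim about the weight and perverse filtrations in the conjectures of \cite{STZ,Trinh}.

Nor do we prove anything here about the infinite dimensional space $\cL_n$. Our results do suggest an algebraic model for it. As the number of vertices grows, polygons approximate curves and $x^{n+1}-z^s$ tends to $x^{n+1}$. Let $\Theta(x^{n+1})$ be the ind-variety of $x$-stable self-dual lattices in $\CC((z))[x]/(x^{n+1})$. Here we take the disjoint union over the two forms given by the coefficient of $x^n$ in $uv$ and in $zuv$. Example \ref{ex:polygons} supports the following statement.

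\begin{conj}
For $n\ge2$, the space of locally convex curves in $\Spin_{n+1}$ from $1$ to the center of $\Quat_{n+1}$ is weakly homotopy equivalent to $\Theta(x^{n+1})$.
\end{conj}

\begin{thebibliography}{99}\small
\bibitem{AGS} E.~Alves, V.~Goulart and N.~Saldanha. Homotopy type of spaces of locally convex curves in the sphere $\mathbb S^3$. arXiv:2205.10928.
\bibitem{AS} E.~Alves and N.~Saldanha. On the homotopy type of intersections of two real Bruhat cells. \emph{Int. Math. Res. Not.}, 2023.
\bibitem{BBMY} R.~Bezrukavnikov, P.~Boixeda Alvarez, M.~McBreen and Z.~Yun. Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers. arXiv:2209.14695.
\bibitem{BB} A.~Bia{\l}ynicki-Birula. Some theorems on actions of algebraic groups. \emph{Ann. of Math.} 98, 1973.
\bibitem{BiquardBoalch} O.~Biquard and P.~Boalch. Wild non-abelian Hodge theory on curves. \emph{Compos. Math.} 140, 2004.
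\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.
\bibitem{Cheng} S.-Y.~Cheng. Liouville theorem for harmonic maps. \emph{Proc. Sympos. Pure Math.} 36, 1980.
\bibitem{Donaldson} S.~Donaldson. Boundary value problems for Yang--Mills fields. \emph{J. Geom. Phys.} 8, 1992.
\bibitem{DW} D.~Dumas and M.~Wolf. Polynomial cubic differentials and convex polygons in the projective plane. \emph{Geom. Funct. Anal.} 25, 2015.
\bibitem{FMS} B.~Ford, H.~Mai and L.~Sze. Self-conjugate simultaneous $p$- and $q$-core partitions and blocks of $A_n$. \emph{J. Number Theory} 129, 2009.
\bibitem{GL} P.~Galashin and T.~Lam. Positroids, knots, and $q,t$-Catalan numbers. \emph{Duke Math. J.} 173, 2024.
\bibitem{GKM} M.~Goresky, R.~Kottwitz and R.~MacPherson. Purity of equivalued affine Springer fibers. \emph{Represent. Theory} 10, 2006.
\bibitem{GS0} V.~Goulart and N.~Saldanha. Locally convex curves and the Bruhat stratification of the spin group. arXiv:1904.04799.
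\bibitem{GS} V.~Goulart and N.~Saldanha. Stratification of spaces of locally convex curves by itineraries. arXiv:1907.01659.
\bibitem{Hamilton} R.~Hamilton. \emph{Harmonic Maps of Manifolds with Boundary}. Lecture Notes in Math. 471, Springer, 1975.
\bibitem{Harris} J.~Harris. Theta-characteristics on algebraic curves. \emph{Trans. Amer. Math. Soc.} 271, 1982.
\bibitem{Hitchin} N.~Hitchin. Lie groups and Teichm\"uller space. \emph{Topology} 31, 1992.
\bibitem{KNPS} L.~Katzarkov, A.~Noll, P.~Pandit and C.~Simpson. Harmonic maps to buildings and singular perturbation theory. \emph{Comm. Math. Phys.} 336, 2015.
\bibitem{LM} Q.~Li and T.~Mochizuki. Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces. arXiv:2010.05401.
\bibitem{Mochizuki} T.~Mochizuki. Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces. \emph{J. Topol.} 9, 2016.
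\bibitem{Piontkowski} J.~Piontkowski. Theta-characteristics on singular curves. \emph{J. London Math. Soc.} 75, 2007.
\bibitem{Saldanha} N.~Saldanha. The homotopy type of spaces of locally convex curves in the sphere. \emph{Geom. Topol.} 19, 2015.
\bibitem{Schaposnik} L.~Schaposnik. Spectral data for $G$-Higgs bundles. arXiv:1301.1981.
\bibitem{SSV} B.~Shapiro, M.~Shapiro and A.~Vainshtein. Skew-symmetric vanishing lattices and intersections of Schubert cells. \emph{Int. Math. Res. Not.}, 1998.
\bibitem{STWZ} V.~Shende, D.~Treumann, H.~Williams and E.~Zaslow. Cluster varieties from Legendrian knots. \emph{Duke Math. J.} 168, 2019.
\bibitem{STZ} V.~Shende, D.~Treumann and E.~Zaslow. Legendrian knots and constructible sheaves. \emph{Invent. Math.} 207, 2017.
\bibitem{Simpson} C.~Simpson. Harmonic bundles on noncompact curves. \emph{J. Amer. Math. Soc.} 3, 1990.
\bibitem{Trinh} M.-T.~Trinh. From the Hecke category to the unipotent locus. arXiv:2106.07444.
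\end{thebibliography}
\end{document}
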